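# Perfect matching modulo m is in P

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed finite abelian group, we give a deterministic polynomial-time algorithm that finds a perfect matching with a prescribed label sum in an arbitrary graph. We also give a deterministic polynomial-time identity test for sums of any fixed number of read-once determinants. The first problem was open for the group of order three, and the second for three determinants.

## 1. Introduction

Sorge [21] studied Eulerian Extension, equivalently Rural Postman, parameterized by the number of components. He proved it equivalent to a matching problem with side constraints, in which a cheap perfect matching must meet each of $j$ given edge classes. He asked whether these problems are fixed-parameter tractable.

Gutin, Wahlström and Yeo [14] and Marx and Pilipczuk [17] gave randomized algorithms for polynomially bounded weights. Inclusion–exclusion expresses the generating polynomial of the solutions as a sum of $2^j$ determinants, and randomness is used to test whether this sum vanishes.

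No deterministic polynomial-time test was known for general sums of this kind, even with three terms. With a fixed number of Sorge's constraints one can avoid the test by guessing $j$ edges. A congruence constraint offers no such shortcut. We solve the identity-testing problem for every fixed number of terms, and the congruence problem in general graphs.

**Theorem 1.** Fix a finite abelian group $\Gamma$. Given a graph $G=(V,E)$, labels $\lambda:E\to\Gamma$ and $\gamma\in\Gamma$, a deterministic polynomial-time algorithm finds a perfect matching with label sum $\gamma$, or reports that none exists.

A *read-once determinant* is a polynomial $\det(A_0+\sum_e x_eA_e)$, where $A_0$ is arbitrary and every other $A_e$ has rank at most one.

**Theorem 2.** Fix $m$. Over any field, one can test deterministically, with polynomially many field operations, whether a linear combination of $m$ given read-once determinants is zero. Over sufficiently large fields these polynomials have explicit hitting sets of quasi-polynomial size.

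**Corollary 3.** Fix $c$ and $\Gamma$. Suppose we are given a directed or undirected multigraph with at most $c$ components, and a list of $\Gamma$-labelled edges that may each be added once. One can decide in deterministic polynomial time whether there is an Eulerian extension with a prescribed label sum.

### Previous results

Theorem 1 is the modular form of the Exact Matching problem of Papadimitriou and Yannakakis [19]. Randomized polynomial time follows from Mulmuley, Vazirani and Vazirani [18]. Deterministic polynomial time was known for $\Gamma=\mathbb Z_2$, by Artmann, Weismantel and Zenklusen [2] for bipartite graphs and by El Maalouly, Steiner and Wulf [7] for general graphs.

For $\mathbb Z_3$ and $\mathbb Z_2^2$ in general graphs, the best deterministic bound was $2^{n^{o(1)}}$. Goel [10] derives it from the recently announced lower bounds for the permanent. A preprint of Du [5] claims that bipartite Exact Matching is in P. That claim would give the bipartite case of Theorem 1, but neither the general case nor Theorem 2. We use neither preprint.

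The case $m=1$ of Theorem 2 is classical [9, 16], with quasi-polynomial hitting sets due to Gurjar and Thierauf [13]. Chatterjee, Ghosh, Gurjar and Raj [3] gave a polynomial-time test for $m=2$.

### What is not proved

The exponents in our running times depend on $\Gamma$ and $m$. They come from compactness, and we give no explicit bounds. We do not handle edge costs. Thus deterministic fixed-parameter tractability of Rural Postman remains open, and we do not improve Frederickson's $n^{O(c)}$ bound [8] for it.

### Method

The algorithm computes a point at which certain minors of each summand are nonzero. It then evaluates the sum at points that differ from this one in boundedly many coordinates. If this test failed, a linear combination of Pfaffians would collapse to a single large monomial. We pass to an infinite homogeneous limit and rule this out, mainly by making one summand vanish to high order.

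The strategy of shifting and then excluding a monomial is that of Shpilka and Volkovich [20] for read-once formulas. Generic shifts of read-once determinants appear in [1]. The limits are the indiscernible sequences of Ehrenfeucht and Mostowski [6]. Case 1 of Theorem 5 uses an argument of zero-forcing type.

## 2. Homogeneous limits

Fields are algebraically closed unless stated otherwise or introduced as subfields. We write $A[I,J]$ for a submatrix and $A[I]$ for $A[I,I]$. We write $I<J$ if every element of $I$ precedes every element of $J$.

A *configuration* on a linearly ordered set $W$ attaches a fixed number of elements of a field $k$ to the empty set (the constants), to each element, and to each pair $e<f$. For $Z\subseteq W$, let $k(Z)$ be the subfield generated by the entries attached to subsets of $Z$.

A configuration is *homogeneous* if $W=\mathbb Q$ and the entries of any two increasing tuples of equal length satisfy the same integer polynomial equations. By quantifier elimination, the tuples then have the same first-order properties. The *gaps* of a finite set are the open intervals into which it cuts $\mathbb Q$.

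**Lemma 4.** Every sequence of configurations of one format, on sets $W_n$ with $|W_n|\to\infty$, has a homogeneous *limit* with the following property. Any finitely many first-order properties of increasing tuples in the limit also hold for all increasing tuples in arbitrarily large subsets of $W_n$, for arbitrarily large $n$. Countably many further yes/no properties of tuples may be carried along in the same way.

*Proof.* Enumerate the equations and the further properties. Ramsey's theorem and a diagonal argument assign truth values to them so that any finitely many of these values are realized as stated. Take an indeterminate for each entry of a configuration on $\mathbb Q$. The equations declared true form a prime ideal. Use the algebraic closure of the fraction field of the quotient. ∎

To *homogenize* an infinite configuration is to take a limit of the constant sequence.

## 3. Diagonal perturbations of large corank

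A matrix $A$ indexed by $W\times W$ is *$r$-degenerate* on a finite set $Z$ if there are an ordering of $Z$ and a matrix $\Lambda$ of rank at most $r$ such that
$$A(e,f)=\Lambda(e,f)\qquad\text{for all } e\le f \text{ in } Z.$$
The ordering need not come from $W$.

Call $A$ *regular* if $W$ is infinite and, for each $r$, the sizes of such sets $Z$ are bounded. Regularity survives adding a matrix of finite rank, passing to an infinite subset, and homogenizing.

**Theorem 5.** If $A$ is regular, then for every $j$ there are a finite set $U$ and an invertible diagonal matrix $X$ such that $A[U]+X$ has corank at least $j$.

The proof needs the following lemma, in which fields are arbitrary.

**Lemma 6.** For every $d$ there is an $s$ for which the following cannot occur. Let $F/k_0$ be a field extension and $V\subseteq F$ a $k_0$-subspace of dimension at most $d$. The elements $p_1,\dots,p_s\in F$ are linearly independent over $k_0$, as are $q_1,\dots,q_s$. For some $h_1,\dots,h_s\in F$,
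$$p_eq_f\in V+k_0h_e+k_0h_f\qquad(e\le f).$$

*Proof.* Otherwise an ultraproduct gives such a family on an infinite ordered set with first elements $1,2$ and last element $\omega$. Enlarge $V$ to contain $h_1,h_2,h_\omega$. For any other $e$, the products $p_1q_e$, $p_2q_e$, $p_eq_\omega$ and $p_eq_e$ lie in $V+k_0h_e$.

Some nonzero combination of $p_1,p_2$ therefore multiplies $q_e$ into $V$. Hence $\zeta_e=p_1q_e$ lies in the finitely generated field $F_0=k_0(V,p_1,p_2,q_\omega)$.

For all but finitely many $e$, neither $\zeta_e$ nor $p_eq_\omega$ lies in $V$. For these $e$ write $p_eq_\omega=\alpha\zeta_e+v$ and $p_eq_e=\beta\zeta_e+v'$, with $\alpha\ne0$ and $v,v'\in V$. Then
$$\alpha\zeta_e^2+v\zeta_e=p_1q_\omega(\beta\zeta_e+v').$$
So $\zeta_e$ satisfies a monic quadratic whose coefficients lie in one fixed finite-dimensional subspace of $F_0$.

On a normal projective model of $F_0$, choose an effective divisor bounding the poles of that subspace. It also bounds the poles of every such $\zeta_e$. Infinitely many independent elements then lie in a finite-dimensional space of sections, a contradiction. ∎

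*Proof of Theorem 5.* Allow $A$ to have a finite set $R$ of extra columns, and put $\rho=|R|$. Regularity refers to the $W\times W$ part. For finitely supported $y\in k^W$, consider the finitely supported row vectors $w$ with
$$w_u+y_u(wA)_u=0\quad(u\in W),\qquad (wA)_f=0\quad(f\in R).$$
Let $\nu(A)$ be the supremum, over $y$, of the dimension of this solution space. It suffices to prove $\nu(A)=\infty$, since we can take $U=\operatorname{supp}y$ and $X=\operatorname{diag}(1/y_u)$.

Choose a regular counterexample, over any field and with any $\rho$, for which $j=\nu(A)$ is smallest. We may assume it is homogeneous. Put $\kappa=j+\rho$.

**Reducts.** Let $U$ be finite and let $T$ be disjoint from $U$. Suppose $w\in k^U\setminus\{0\}$ and $y\in k^U$ satisfy $w_u+y_u(wA)_u=0$ on $U$ and $(wA)_f=0$ on $T\cup R$. Define a matrix $N$ with rows $U\cup T$ by
$$N(v,u)=\delta_{vu}+y_uA(v,u)\quad(u\in U),\qquad N(v,f)=A(v,f)\quad(f\in T\cup R).$$
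The corank of $N[U]$ is at most $\kappa$. Choose an invertible submatrix $N[U',U'']$ of $N[U]$ with $|U\setminus U'|\le\kappa$. Its Schur complement, restricted to the rows $T$, is a matrix $A'$ on $T$ with extra columns $R\cup(U\setminus U'')$. Call $A'$ a *reduct*.

Every solution for $A'$ extends to a solution for $A$. The vector $w$ is a further solution, and it vanishes on $T$. Hence
$$\nu(A')\le j-1.\tag{1}$$

**Case 1: the blocks $A[I,J]$ with $I<J$ have bounded rank, possibly after reversing the order.** Take a large finite set $U$, and let $T$ consist of all later elements. The space
$$V_0=\{w\in k^U:(wA)_f=0\text{ for all }f\in T\cup R\}$$
has codimension at most some $r$ independent of $U$.

Suppose some nonzero $w\in V_0$ has $(wA)_u\ne0$ whenever $w_u\ne0$. It gives a reduct that differs from $A[T]$ by finite rank and so is regular. This contradicts (1) and minimality.

Otherwise, on every nonzero subspace of $V_0$ there is a $u$ for which $(wA)_u$ vanishes identically and $w_u$ does not. To see this, consider a general vector of the subspace. Starting with $V_0$, choose such an index $u_l$ for $V_{l-1}$ and put $V_l=\{w\in V_{l-1}:w_{u_l}=0\}$.

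This produces $\dim V_0$ coordinates on $V_0$. The $i$-th dual basis vector is the unit vector at $u_i$ plus a vector $z_i$ supported on the at most $r$ unchosen indices. It lies in $V_{i-1}$, so
$$A(u_i,u_l)=-(z_iA)_{u_l}\qquad(l\le i).$$
Thus $A$ is $r$-degenerate on arbitrarily large sets, a contradiction.

**Case 2: every square block $A[I,J]$ with $I<J$ or $I>J$ is nonsingular.** By homogeneity this is the remaining case. We use three facts.

- **(F1)** Let $G$ consist of at least $|Z|+\rho$ points in one gap of $Z$. Then the rows of $A[Z,G]$ are independent, and no column of $A[G,Z]$ is spanned by the other columns of $A[G,Z\cup R]$. Otherwise, move the offending index slightly. The resulting infinitely many rows or columns would span fewer than $|G|$ dimensions on $G$.
- **(F2)** For $g\notin Z$, the entries $(A(v,g))_{v\in Z}$ are linearly independent over $k(Z)$, as are $(A(g,v))_{v\in Z}$. A relation would hold throughout the gap of $g$, contrary to (F1).
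- **(F3)** The field $k(Z)$ is infinite if $|Z|\ge2$. Otherwise the entries above the diagonal take finitely many values, and so are constant on an infinite subset.

Fix a finite set $T$ of positive rationals. Consider finite sets $U$ of negative rationals with $|U|\ge2(|T|+\rho+2)$. For $T_0\subseteq T$ put
$$V_U(T_0)=\{w\in k^U:(wA)_f=0\text{ for all }f\in T_0\cup R\}.$$
Call $w\in V_U(T)$ *admissible* if its coordinates lie in $k(U\cup T)$ and $(wA)_u\ne0$ for all $u\in U$. By (F1) and (F3), admissible vectors are Zariski dense in $V_U(T)$. Each gives reducts, with $y_u=-w_u/(wA)_u$.

Choose $U,w,U',U''$ so that the $T\times T$ part of the reduct $A'$ has as many nonzero minors as possible.

As $|T|\to\infty$, these reducts have boundedly many extra columns and satisfy (1). By minimality their limit is not regular. So for some fixed $r$, the reducts are $r$-degenerate on arbitrarily large sets.

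On such a set write $\Lambda(e,f)=\alpha_e\cdot\beta_f$ with $\alpha_e,\beta_f\in k^r$, and use the ordering that witnesses degeneracy. At most $2r$ elements have $\alpha_e$ outside the span of the earlier $\alpha$'s or $\beta_e$ outside the span of the later $\beta$'s. Let $H$ be a longest run of consecutive elements avoiding them. Choose a maximal nonsingular submatrix $A'[I_0,J_0]$ with rows before $H$ and columns after $H$. Then $|I_0|\le r$ and
$$\det A'[I_0+e,\,J_0+f]=0\qquad(e\le f\text{ in }H).\tag{2}$$
The set $H$ can be arbitrarily large. We will contradict Lemma 6 by differentiating (2).

*Equation (2) persists on a larger space.* Add a new negative index $g$ to obtain $U^+$, put $w_g=0$, and add $g$ to $U'$ and $U''$. By (F2), $w$ remains admissible, and the reduct is unchanged. By maximality, the minor in (2) vanishes identically as a rational function on $V_{U^+}(T)$.

Put $T_0=I_0\cup J_0\cup\{e,f\}$. The minor involves no entry attached to an element $a\in T\setminus T_0$. By homogeneity it still vanishes when $a$ is moved slightly. By (F1), it therefore vanishes on infinitely many distinct hyperplanes of $V_{U^+}(T-a)$, hence on that whole space. Repeating this shows that it vanishes on $V_{U^+}(T_0)$.

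*Differentiation.* Let $P_e$ be the row vector supported on $U'\cup I_0\cup\{e\}$, with $e$-coordinate $1$, that annihilates the columns $U''\cup J_0$ of $N$. Let $Q_f$ be the column vector supported on $U''\cup J_0\cup\{f\}$, with $f$-coordinate $1$, that is annihilated by the rows $U'\cup I_0$.

Equation (2) says that $P_eNQ_f=0$. Its derivative at $w$, in a direction $\dot w\in V_{U^+}(T_0)$, is
$$\sum_{u\in U^+}\dot y_u\,(P_eA)_u\,Q_f(u)=0.$$
Differentiating $(wN)_u=0$ gives $\dot y_u(wA)_u=-(\dot wN)_u$. Put
$$z_u=\frac{(P_eA)_u\,Q_f(u)}{(wA)_u}\qquad(u\in U^+).$$
Then $\dot w\,N[U^+]\,z=0$ for all $\dot w\in V_{U^+}(T_0)$. Hence $z$ extends to a vector in the right kernel of $N[U^+,U^+\cup T_0\cup R]$.

Let $k_0=k(U\cup T)$. The coordinates of $z$ on $U$ lie in $k_0$. Its coordinates on $T_0\cup R$ can also be chosen in $k_0$, by solving the equations in the rows $U$. The equation in row $g$ is unaffected by this choice. Indeed, by homogeneity and $|U|\ge|T|+\rho$, row $g$ of $A[U^+,T\cup R]$ is spanned by the rows $U$.

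Let $\mathcal K(Z)$ be the right kernel of $N[U,U\cup Z\cup R]$ over $k_0$. Since $y_g=0$, deleting the $g$-coordinate of $z$ gives a vector $z'\in\mathcal K(T_0)$. Row $g$ gives $z_g=\phi(z')$, where $\phi$ is a $k_0$-linear map independent of $e$ and $f$.

Choose $T_1\subseteq T$ with $|T_1|\le\kappa$ such that, on the rows $U$, the columns $U\cup T_1$ span the columns $T$. For $e\in H\setminus T_1$ choose $b_e\in\mathcal K(T_1+e)$ with $e$-coordinate $1$. For $e\in T_1$ put $b_e=0$. Then
$$z'\in\mathcal K(I_0\cup J_0\cup T_1)+k_0b_e+k_0b_f,$$
and the first summand has dimension at most $2r+2\kappa+\rho$.

Finally, $z_g=p_eq_f$, where $p_e=(P_eA)_g/(wA)_g$ and $q_f=Q_f(g)$. By (F2), both families are linearly independent over $k_0$. Applying $\phi$ gives the situation excluded by Lemma 6. ∎

## 4. Unit equations

Give each $e\in W$ a space $L_e=k^2$, with basis $e^1,e^2$ (its *legs*) and standard alternating form $\Omega_e$. An *array* is an alternating form $K$ on $\bigoplus_eL_e$. In submatrix notation, an element stands for both of its legs. Put $p_K(S)=\operatorname{Pf}K[S]$ for finite $S$. An array is *bipartite* if $K(e^1,f^1)=K(e^2,f^2)=0$ for all $e,f$.

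If $U$ and $S$ are disjoint and all $y_u\ne0$, then
$$\sum_{B\subseteq U}y^Bp_K(B\cup S)=y^U\operatorname{Pf}\Big(K+\sum_{u\in U}y_u^{-1}\Omega_u\Big)[U\cup S].\tag{3}$$
If the $U$-block on the right has corank greater than $2|S|$, then (3) is zero. If that block is invertible, then (3) is a nonzero constant times $p_{K'}(S)$, where $K'$ is its Schur complement. The array $K'$ differs from $K$ by finite rank, and is bipartite if $K$ is.

Call $K$ *$r$-degenerate* on $Z$ if there are an ordering of $Z$, nonzero vectors $\ell_e\in L_e$ and a matrix $\Lambda$ of rank at most $r$ such that
$$K(\ell_e,f^\beta)=\Lambda(e,f^\beta)\qquad(e\le f,\ \beta=1,2).$$
Define *regular* as before.

**Lemma 7.** Let $K$ be homogeneous.

1. If $u$ is supported on $Z$ and $K(u,L_f)=0$ for $2|Z|$ elements $f>Z$, then this holds for all $f>Z$.
2. The following are equivalent:
   - (a) $K$ is not regular.
   - (b) For some $r$, $K$ is $r$-degenerate on a set of $(3r+3)^2$ elements.
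   - (c) Possibly after reversing the order, there is a vector $u\ne0$, with last support element $e$, such that $K(u,L_f)=0$ for all $f\ge e$.

*Proof.* For part 1, consider the vectors supported on $Z$ that are orthogonal to a set $F>Z$. The dimension of this space depends only on $|F|$. Once it stops decreasing it stays constant, and this happens by $|F|=2|Z|$.

In part 2, (a) implies (b) by definition. Assume (b). By the Erdős–Szekeres theorem, we may take $3r+3$ of the elements in increasing order, after reversing the order of $\mathbb Q$ if necessary. A dependence among the first $r+1$ rows of $\Lambda$ gives a vector $u$ as in (c), by part 1.

Assume (c), and let $I=\operatorname{supp}u\setminus\{e\}$. By homogeneity, every $e'>I$ has such a vector $\ell_{e'}+z_{e'}$, with $z_{e'}$ supported on $I$. Hence $K$ is $2|I|$-degenerate on every finite set after $I$. ∎

A *unit equation* is an identity
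$$\sum_{i=1}^mc_i\,p_{K_i}(S)=\begin{cases}1&S=\varnothing,\\0&S\ne\varnothing,\end{cases}\tag{4}$$
valid for all finite $S$. Call it *flexible* if the characteristic is zero and there are **nonzero** two-forms $D_i(e,f)\in L_e^*\wedge L_f^*$, for all $i$ and all $e<f$, such that (4) remains true for
$$K_i+\sum_{e<f}\varepsilon_{ef}D_i(e,f).$$
Here the $\varepsilon_{ef}$ are commuting variables with square zero.

**Proposition 8.** A unit equation whose arrays are all regular cannot be flexible, and its arrays cannot all be bipartite.

*Proof.* Take a counterexample of either kind with $m$ minimal. Then $m\ge1$. Homogenize it, including the forms $D_i$. In the bipartite case put $D_i=0$.

**Step 1: the forms $D_i$.** Consider the flexible case. Recall that $p_K(S)$ is the coefficient of $\bigwedge_{e\in S}\Omega_e$ in the exterior exponential of $K[S]$. For $e<e'<g<g'$ write
$$D_i(e,g)\wedge D_i(e',g)\wedge D_i(e,g')\wedge D_i(e',g')=t_i\,\Omega_e\wedge\Omega_{e'}\wedge\Omega_g\wedge\Omega_{g'}.$$
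Apply the deformed equation to $S\cup\{e,e',g,g'\}$ and extract these four $\varepsilon$'s. This gives the deformed equation on the remaining elements, with coefficients $c_it_i$ and right side always zero. If some $t_i$ were nonzero, subtracting a multiple would remove a term. So all $t_i=0$.

Fix $i,e,e'$ and write $D_i(e,g)\wedge D_i(e',g)=\Omega_g\wedge E_g$. If the $2\times2$ blocks $D_i$ had rank two, then $E_g\wedge E_g\ne0$, while $E_g\wedge E_{g'}=0$ for $g\ne g'$. The $E_g$ would be infinitely many independent vectors in a four-dimensional space.

So every block has rank one. The deformed Pfaffians are then multilinear in $\varepsilon$, and **(4) holds for arbitrary field values of $\varepsilon$.**

Write $D_1(e,g)=\xi_{eg}\wedge\eta_{eg}$, with $\xi_{eg}\in L_e^*$ and $\eta_{eg}\in L_g^*$. Up to sign, $t_1$ is a product of four $2\times2$ determinants, one at each element. By homogeneity, at least one of the following holds:

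- (α) $\xi_{eg}$ is proportional to a covector $\xi_e$ independent of $g$;
- (β) $\eta_{eg}$ is proportional to a covector $\eta_g$ independent of $e$.

We claim that there are nonzero covectors $\xi_e,\eta_e$ with the following property.

> (∗) For finite $I<J$, we may add any combination of the forms $\xi_e\wedge\eta_f$, with $e\in I$ and $f\in J$, to $K_1$. After suitable changes to the other blocks $K_i[I,J]$, and after discarding finitely many other elements, the deformed equation still holds.

If both (α) and (β) hold, choose the values $\varepsilon_{ef}$ accordingly.

If only (α) holds, put $\eta_f=\xi_f$. Give each pair $(e,f)\in I\times J$ its own later element $g$, and define $P_i(e,f)$ by
$$D_i(e,g)\wedge D_i(f,g)=\Omega_g\wedge P_i(e,f).$$
These blocks have rank at most one, and $P_1(e,f)$ is a nonzero multiple of $\xi_e\wedge\xi_f$. Add $\sum Y_{ef}P_i(e,f)$ to each $K_i$. In (4), the coefficient of a nonempty product of $Y_{ef}$'s for the set $S$ equals the coefficient of $\prod\varepsilon_{eg}\varepsilon_{fg}$ for $S$ enlarged by the corresponding $g$'s. It is therefore zero, which proves (∗). The case of (β) alone is symmetric.

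**Step 2: large corank.** For every $j$ we make a block $(K_1+\sum_{u\in U}x_u\Omega_u)[U]$, with all $x_u\ne0$, have corank at least $j$. We may use (∗).

Suppose first that $K_1$ has finite rank on the span of some nonzero vectors $\ell_e\in L_e$, one for each $e$. This includes the bipartite case. Choose $\ell'_e$ with $\Omega_e(\ell_e,\ell'_e)=1$. The matrix $A(e,f)=K_1(\ell_e,\ell'_f)$ is regular because $K_1$ is. Theorem 5 gives arbitrarily large left kernels of $A[U]+X$. A subspace of bounded codimension is also orthogonal to every $\ell_f$, and this gives the required corank.

Otherwise, choose $I<J$ such that $K_1$ has rank at least $6j$ on both $\bigoplus_{e\in I}\ker\xi_e$ and $\bigoplus_{f\in J}\ker\eta_f$. Put $U=I\cup J$, $\Omega=\sum_{u\in U}\Omega_u$ and $M=K_1[U]+x\Omega$. Then
$$M^{-1}=x^{-1}\Omega^{-1}-x^{-2}\Omega^{-1}K_1[U]\,\Omega^{-1}+O(x^{-3}).$$
For general $x$, the alternating form $M^{-1}$ therefore has rank at least $6j$ on the span of the $\xi_e$, and on the span of the $\eta_f$.

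For this form, choose $j$ mutually orthogonal symplectic pairs $(\eta,\eta')$ in the second span. Then choose $j$ such pairs $(\xi,\xi')$ in the first span, orthogonal to all of them. Use (∗) to add
$$\pi=\sum(\xi\wedge\eta+\xi'\wedge\eta').$$
In each of the $j$ quadruples, $\pi M^{-1}$ exchanges $\xi$ and $\eta'$. So $M+\pi$ annihilates the $j$ independent vectors $M^{-1}(\xi-\eta')$.

**Step 3: removing a term.** Fix $h$, and apply Step 2 with corank greater than $2(m+1)h$. Substitute $y_u=1/x_u$ on $U$ in the generating series $\sum_Sy^Sp_{K_i}(S)$. On the infinitely many unused elements we obtain
$$\sum_ic_iF_i(y,\varepsilon)=1.$$
By (3), $F_1$ has no term of $y$-degree at most $(m+1)h$.

Start with $Z=\varnothing$. Suppose some $F_i$ vanishes identically for $y$ supported on $Z$, but not for $y$ supported on $Z\cup S$, where $|S|\le h$. Then replace $Z$ by $Z\cup S$. This happens at most $m$ times. Give the variables $y$ and $\varepsilon$ within the final $Z$ general values, and set the $\varepsilon$'s leaving $Z$ to zero.

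Now each $F_i$ either has a nonzero constant term or has no term of degree at most $h$. The series $F_1$ is of the second kind. By (3), those of the first kind come from Schur complements, which are regular and have the same forms $D_i$.

We have obtained an equation of the original kind with fewer than $m$ terms, valid for $|S|\le h$. Homogenize it. By Lemma 7, its arrays are not $r$-degenerate on $(3r+3)^2$ elements, for any $r$. This bound does not depend on $h$. A limit as $h\to\infty$ is therefore a regular counterexample with fewer terms. ∎

## 5. Generic points and the proof of Theorem 2

A *pencil* is an alternating matrix
$$H(x)=H_0+\sum_ex_e\,Q_e\begin{pmatrix}0&1\\-1&0\end{pmatrix}Q_e^{\mathsf T},$$
where each $Q_e$ has two columns and $f=\operatorname{Pf}H$ is not the zero polynomial. The polynomial $f$ is multilinear.

Let $Q$ consist of all the blocks $Q_e$, and put $B(x)=Q^{\mathsf T}H(x)^{-1}Q$. A *border minor of order $s$* is $\det H$ times an $s\times s$ minor of $B$. It is a polynomial, and order zero gives $\det H$.

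A point $a$ is *$r$-generic* for a list of pencils if none of their nonzero border minors of order at most $r$ vanishes at $a$. The *order* of a nonzero polynomial $g$ at $a$ is the least degree of a monomial of $g(a+z)$.

**Lemma 9.** Fix $m$. Suppose that for every $r$, some nonzero linear combination $g$ of the Pfaffians of at most $m$ pencils has order greater than $r$ at an $r$-generic point $a$. Then the arrays (5) below have a limit that satisfies a unit equation and is regular.

*Proof.* Let $W$ be the support of a lowest-degree monomial of $g(a+z)$. For $z$ supported on $W$ we have $g(a+z)=c\prod_{e\in W}z_e$, with $c\ne0$. Let $t$ be an indeterminate and put $b=a+t\mathbf 1_W$. For each pencil define
$$K=-t\sum_{e\in W}\Omega_e-t^2B(b)[W].\tag{5}$$
The standard expansion of the Pfaffian is
$$f(b+\delta)=f(b)\sum_S\delta^S\operatorname{Pf}(-B(b)[S]).$$
Substituting $z_e=t/(1-ty_e)$ and $\delta_e=z_e-t$ gives
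$$f(a+z)\prod_{e\in W}(1-ty_e)=f(b)\sum_Sy^Sp_K(S).$$
For $g$, the left side is the nonzero constant $ct^{|W|}$. This is a unit equation on $W$. Take a limit as $r\to\infty$.

Let $b'$ be $b$ with its $e$-coordinate reset to $a_e$. A polynomial that is nonzero at $a$ is nonzero at $b'$. In particular $H(b')$ is invertible. By the Woodbury identity, $K[e]$ is invertible, and its Schur complement in $K$ has off-diagonal blocks $-t^2B(b')$.

A minor of $B$ of order at most $r$ that is nonzero at $b$ is nonzero at $a$, and hence at $b'$. So in the limit, for disjoint finite $I,J,\{e\}$,
$$\operatorname{rank}K[I+e,J+e]\ge\operatorname{rank}K[I,J]+2.\tag{6}$$

Suppose $u$ is as in Lemma 7(c). Let $I=\operatorname{supp}u\setminus\{e\}$, and let $J$ consist of $2|I|$ elements after $e$. By part 1 of that lemma, the left kernel of $K[I+e,J+e]$ contains the left kernel of $K[I,J]$. It also contains $u$. This contradicts (6), so $K$ is regular. ∎

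*Proof of Theorem 2.* Discard the determinants that are identically zero. Write each remaining matrix as $M=A_0+\sum_ex_eu_ev_e^{\mathsf T}$ and use the pencil
$$H=\begin{pmatrix}0&M\\-M^{\mathsf T}&0\end{pmatrix},\qquad Q_e=\begin{pmatrix}u_e&0\\0&v_e\end{pmatrix}.$$
Its Pfaffian is $\pm\det M$, and its array (5) is bipartite. Lemma 9 and Proposition 8 give a constant $r=r(m)$ such that every nonzero combination $g$ has order at most $r$ at every $r$-generic point $a$. Since $g$ is multilinear,
$$g\ne0\iff g(a+\mathbf 1_S)\ne0\text{ for some }S\text{ with }|S|\le r.\tag{7}$$

It remains to find $a$. Up to sign, each nonzero minor of $B$ is a product of two minors of $(v_e^{\mathsf T}M^{-1}u_f)_{e,f}$. Multiplying such a minor by $\det M$ gives, up to sign, the determinant of $M$ bordered by constant vectors. This is again a read-once determinant.

So we need a common nonzero point of polynomially many nonzero read-once determinants. As in simultaneous matrix completion [15], fix the variables one at a time, using the test for a single determinant [9, 16]. Each determinant excludes at most one value per step. If the field is too small, pass to an extension of logarithmic degree.

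For the hitting set, interpolate a curve through the quasi-polynomial hitting set for single read-once determinants [13]. Each nonzero bordered determinant restricts to a nonzero polynomial of quasi-polynomial degree on this curve. One of quasi-polynomially many points on the curve is therefore $r$-generic. Apply (7) at each of them. ∎

## 6. General graphs: proof of Theorem 1

Assume that $G$ has a perfect matching. For each character $\chi$ of $\Gamma$, let $H_\chi$ be the Tutte matrix with entries $\pm\chi(\lambda(e))x_e$. It is a pencil: for $e=uv$, the columns of $Q_e$ are $\chi(\lambda(e))$ times the unit vector at $u$, and the unit vector at $v$. Orthogonality of characters gives
$$g=\frac1{|\Gamma|}\sum_\chi\overline{\chi(\gamma)}\operatorname{Pf}H_\chi=\sum_{M:\ \lambda(M)=\gamma}\pm x^M,$$
where $M$ ranges over perfect matchings. We must decide whether $g=0$.

The arrays are no longer bipartite. We choose the point $a$ more carefully, so that the unit equation can be made flexible.

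### 6.1 Choosing the point

Number the edges, and order monomials lexicographically with the last variable most significant. Call an $r$-generic point $a$ *strongly $r$-generic* if $h(a)\ne0$ for every $h=P(\Delta_1,\dots,\Delta_l)$ such that:

- $l\le r$, and the $\Delta_i$ are nonzero border minors of one $H_\chi$, of order at most $r$;
- $P$ is a nonzero integer polynomial whose degree and absolute coefficients are at most $r$;
- the terms of $P$ give pairwise distinct leading monomials in $x$.

We use a theorem of Cunningham and Geelen [4]. Let $T_1,T_2$ be disjoint vertex sets of equal size. A *perfect path-matching* consists of $|T_1|$ disjoint paths from $T_1$ to $T_2$, together with a perfect matching of the remaining vertices. Its vector is $1$ on path edges, $2$ on matching edges and $0$ elsewhere. Their theorem describes the convex hull of these vectors by inequalities with left-hand coefficients in $\{0,\pm1\}$, which can be separated in polynomial time.

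**Lemma 10.** Every nonzero border minor of $H_\chi$ has its leading exponent in $\{0,1,2\}^E$, and its leading coefficient is a $2|\Gamma|$-th root of unity. For fixed $r$, a strongly $r$-generic point with polynomially bounded integer coordinates can be found in polynomial time.

*Proof.* By Jacobi's identity, a nonzero border minor $\Delta$ is a $2|\Gamma|$-th root of unity times a minor of $H_\chi$. The terms of that minor consist of cycles and of paths from row-only vertices to column-only vertices.

Terms containing an odd cycle cancel in pairs. The exponent of a term containing longer even cycles is an average of path-matching vectors. Each path-matching vector arises from exactly one term. So the Newton polytope of $\Delta$ is a path-matching polytope, and the first assertion follows.

For a nonzero polynomial $h$, let $h^{(i)}(x_1,\dots,x_i)$ be its leading coefficient as a polynomial in the variables after $x_i$. We first show how to evaluate $\Delta^{(i)}$.

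Its terms lie on the face that maximizes $\sum_{e>i}3^e\mu_e$. The ellipsoid method finds an optimal dual solution supported on polynomially many of the describing inequalities [11]. Summing the inequalities in its support gives a polynomially bounded integer vector $w$ that defines the same face. Multiply each variable $x_e$ by $z^{w_e}$, set $x_e=1$ for $e>i$, and extract from the determinant the coefficient of the optimal power of $z$. This evaluates $\Delta^{(i)}$. The same optimization finds the leading exponent of $\Delta$, or shows that $\Delta=0$.

There are polynomially many polynomials $h$ that must not vanish, including the border minors themselves. For each of them, $h^{(i)}$ is an explicit combination of products of the $\Delta^{(i)}$. Moreover, $h^{(0)}$ is a nonzero constant, $h^{(|E|)}=h$, and $h^{(i-1)}$ is a coefficient of $h^{(i)}$ as a polynomial in $x_i$.

Choose $a_1,a_2,\dots$ in turn, keeping every $h^{(i)}(a_1,\dots,a_i)$ nonzero. Each $h$ excludes at most $2r$ values per step. ∎

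It now suffices to show that, for some $r=r(\Gamma)$, a nonzero $g$ has order at most $r$ at every strongly $r$-generic point. Then (7) decides the problem. Deleting edges while the answer remains positive finds a matching.

Suppose no such $r$ exists, and form the limit of Lemma 9. Include $t$ and the values $\det H_\chi(b)$ among the constants. Also carry along the leading coefficients of the border minors, and all integer linear equations and lexicographic inequalities among their leading exponents. These exponents then lie in an ordered abelian group, and all this information is homogeneous.

### 6.2 Algebraic dependence forces bounded rank

Let $k_{ef}$ be the field generated by all entries of the limit except those attached to the pair $\{e,f\}$. Call one of its arrays $K$ *tame* if the entries of $K[e,f]$ are algebraic over $k_{ef}$. By homogeneity this does not depend on the pair.

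**Lemma 11.** If $K$ is tame, then the blocks $K[I,J]$ with $I<J$ have bounded rank.

*Proof.* There is a finite set $Z$ such that the entries of $K[e,f]$ are algebraic over the compositum of $k(Z+e)$ and $k(Z+f)$. Enlarging $Z$, we may assume that this holds for all $e\in G_1$ and $f\in G_2$, where $G_1<G_2$ are gaps of $Z$. Let $d$ be the number of entries attached to subsets of $Z+e$ that contain $e$. Put $s=5^d+1$.

Suppose the ranks are unbounded. Then for some legs $\alpha,\beta$, all square matrices $(K(e^\alpha,f^\beta))$ with rows before columns are nonsingular. Fix $s$ columns in $G_2$. For increasing rows in $G_1$, let $[e_1\cdots e_s]$ be the corresponding border minor. All these minors have the same leading coefficient.

Fix all but two consecutive rows. Write $[uv]$ for the minor with these two rows $u<v$, and $\langle uv\rangle$ for its leading exponent. For four increasing rows labelled $1,2,3,4$, the Plücker relation is
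$$[13][24]=[12][34]+[14][23].$$
The two products on the right cannot have equal leading exponents, because the leading coefficient would double. So exactly one has the leading exponent of the left side. By homogeneity it is always the same one.

If it were the first product, the quadruples $1234$ and $1235$ would give
$$\langle25\rangle+\langle34\rangle=\langle24\rangle+\langle35\rangle.$$
Both products would then attain the leading exponent for $2345$. So it is the second product, and
$$\langle12\rangle-\langle13\rangle<\langle24\rangle-\langle34\rangle.\tag{8}$$

Choose $p_1<\dots<p_{s-1}<q_1<\dots<q_{s-1}$ in $G_1$. For $e$ between $p_{s-1}$ and $q_1$, put
$$\Delta_i(e)=[p_1\cdots p_i\;e\;q_{i+1}\cdots q_{s-1}]\qquad(0\le i<s),$$
and let $\mu_i(e)$ be its leading exponent. By (8), for $e<e'$ the $s$ differences $\mu_i(e)-\mu_i(e')$ are distinct.

In a finite instance these differences lie in $\{-2,\dots,2\}^E$. A subspace of dimension $d$ contains at most $5^d$ such vectors. Hence some $d+1$ of the differences satisfy no nontrivial integer relation.

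For these $d+1$ indices $i$ and any $e_1<\dots<e_n$, the exponents $\mu_i(e_l)$ also satisfy no nontrivial integer relation. Indeed, moving one $e_l$ slightly and subtracting would give a relation among the differences. Strong genericity now shows that the $(d+1)n$ values $\Delta_i(e_l)$ at $b$ are algebraically independent in the limit.

By (5), each value is a constant times a minor of $K$. Tameness bounds their transcendence degree by $dn+O(1)$ as $n\to\infty$. This is a contradiction. ∎

### 6.3 Removing the tame arrays

**Lemma 12.** There are a finite set $U$ and scalars $\tau_B$ for $B\subseteq U$, with $\tau_\varnothing=1$, such that
$$\sum_{B\subseteq U}\tau_B\,p_K(B\cup S)=0$$
for every tame array $K$ and every finite $S>U$.

*Proof.* Consider one tame $K$. On the exterior algebra of $\bigoplus_eL_e$, let $\psi(v)$ act from the right as wedging with $v$ plus contraction with $K(\cdot,v)$. Wick's formula says that $p_K(S)$ is the scalar part of
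$$1\cdot\prod_{e\in S}\psi(e^1)\psi(e^2),$$
with the product in increasing order.

Let $N$ be the space of vectors orthogonal to all sufficiently late elements. By Lemma 7, each of them is orthogonal to everything after its support. By Lemma 11, the quotient $C=(\bigoplus_eL_e)/N$ is finite-dimensional. Choose a finite set $I$ whose legs span $C$.

For $e>I$, the functional $K(\cdot,e^\beta)$ on vectors supported before $e$ descends to $C$. So the action of $\psi(e^1)\psi(e^2)$ descends to an operator $\Theta_e$ on $\bigwedge C$. We show that $\Theta_e$ is invertible.

Choose $u_\alpha$ supported on $I$ with $e^\alpha-u_\alpha\in N$. Put $b_{\alpha\beta}=K(u_\alpha,e^\beta)$ and $d=K(e^1,e^2)-b_{12}$. Let $\psi_\beta$ be wedging with the class of $e^\beta$ plus contraction with the descended functional. Then
$$\Theta_e=d+\psi_1\psi_2,\qquad\psi_\alpha^2=b_{\alpha\alpha},\qquad\psi_1\psi_2+\psi_2\psi_1=b_{12}+b_{21}.$$
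Consequently
$$\Theta_e\,(d+\psi_2\psi_1)=d^2+d(b_{12}+b_{21})+b_{11}b_{22}=\det\big(K(e^\alpha-u_\alpha,e^\beta)\big)_{\alpha,\beta}.$$
This determinant is nonzero, since otherwise Lemma 7(c) would hold.

Now let $\Theta_e$ denote the direct sum of these operators over all tame arrays, and choose $I<e_1<e_2<\cdots$. The products $\Theta_{e_1}\cdots\Theta_{e_l}$ are linearly dependent. Cancel the shortest product occurring in a dependence. This expresses the identity as a combination of nonempty increasing products, which gives the scalars $\tau_B$. ∎

### 6.4 The remaining equation is flexible

For each pair $\{e,f\}$, choose a transcendence basis over $k_{ef}$ among its entries. Assign general integer values to this basis to define a $k_{ef}$-derivation $\partial_{ef}$. For each array $K_i$ put
$$D_i(e,f)=\partial_{ef}K_i[e,f].$$
The characteristic is zero, so $D_i(e,f)$ vanishes for the tame arrays and is nonzero for all the others.

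The entries of the pair $\{e,f\}$ are algebraic over the chosen basis together with $k(Z+e)$ and $k(Z+f)$, for some finite $Z$. Hence the entries of $D_i(e,f)$ lie in $k(Z+e+f)$. By homogeneity, $Z$ can be moved to avoid any given element. Therefore every other derivation $\partial_{e'f'}$ annihilates $D_i(e,f)$.

Apply the ring homomorphisms $1+\varepsilon_{ef}\partial_{ef}$ to (4), for all pairs in $S$. This shows that (4) holds for the deformed arrays $K_i+\sum\varepsilon_{ef}D_i(e,f)$.

Take $U$ and $\tau$ from Lemma 12, and keep only the $\varepsilon$'s between elements after $U$. Sum the equations for $B\cup S$ with weights $\tau_B$. The tame terms disappear, and the right side is unchanged.

The scalars $\tau_B$ define a linear functional on multilinear polynomials in $(y_u)_{u\in U}$. Any such functional is a finite combination of evaluations at points of any given Zariski-dense set. Use points where all $y_u$ are nonzero and all the $U$-blocks in (3) are invertible.

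By (3), we obtain a unit equation whose arrays are Schur complements of the non-tame arrays. They are regular and retain the nonzero forms $D_i$. The equation is therefore flexible, contrary to Proposition 8. This proves Theorem 1. ∎

## 7. Proof of Corollary 3

Enumerate a set of at most $c-1$ added edges that connects the components. It remains to choose further edges with a prescribed label sum and a prescribed balance, or degree parity, at every vertex.

Represent each available edge by two adjacent nodes, one at each end, and give the edge between them the original label. Matching these two nodes means choosing the edge. All other edges have label zero.

In the undirected case, make the nodes at each vertex a clique. Add one node to the clique if the number of unchosen edges at that vertex must be odd.

In the directed case, join the incoming nodes at each vertex completely to its outgoing nodes. The difference between the numbers of unchosen incoming and outgoing arcs is prescribed. Add that many nodes to the deficient side, each joined to the whole other side.

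Perfect matchings give exactly the valid edge sets, so Theorem 1 applies. ∎
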